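\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\vep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}

\newtheorem{theorem}{Theorem}[section]
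\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Poisson deformations and finiteness of symplectic resolutions]{The universal Poisson deformation of symplectic resolutions and a finiteness theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in each dimension only finitely many symplectic singularities admit a projective symplectic resolution, once the Milnor numbers of their $ADE$ singularities in codimension two are bounded. In particular, the dimension and the Namikawa--Weyl group determine a conical symplectic resolution up to finitely many possibilities, and small contractions of symplectic manifolds have finitely many local models in each dimension. The main step is a description of the universal Poisson deformation: over a very general plane of parameters, it is generically a torus fibration whose base lies in a bounded family. As another application, we give an asymptotically sharp upper bound for the second Betti number of a conical symplectic resolution.
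\end{abstract}
\maketitle

\section{Introduction}

A conical symplectic variety is an affine symplectic variety $(X,\om)$ (\cite{Be}) with a good $\C^*$-action which makes $\om$ homogeneous. A projective symplectic resolution $\pi:Y\to X$ of such a variety is called a conical symplectic resolution. Examples come from nilpotent orbits, Slodowy slices, quiver varieties and hypertoric varieties. By the solution of Kaledin's conjecture (\cite{NO}, \cite{XZ2}), conical symplectic resolutions are the local models of all projective birational contractions of smooth symplectic varieties. Their classification is a basic open problem.

For hypertoric varieties, Nagaoka \cite{Nag} solved this problem by using the universal Poisson deformation. A $2n$-dimensional affine hypertoric variety attached to a unimodular matrix is given by a simple regular matroid of rank $n$ together with multiplicities $\ell_1,\ldots,\ell_s$. There are finitely many such matroids, since $s\leq\binom{n+1}{2}$ by Heller's theorem \cite{He}, and $\ell_i$ records a singularity of type $A_{\ell_i-1}$ in codimension two. Thus, in a fixed dimension, hypertoric varieties can be infinite in number only because their surface singularities grow. The purpose of this paper is to prove the same for \emph{all} symplectic resolutions.

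\vspace{2pt}

To state the results, recall that a symplectic variety $X$ has a transversal $ADE$ singularity along each symplectic leaf of codimension two. Let $\mu(X)$ be the largest Milnor number of these singularities. We put $\mu(X)=0$ if there is no such leaf, as is the case when $X$ is terminal. For a germ $(X,x)$ we use only the leaves whose closures contain $x$.

\begin{theorem}[cf.\ Theorem \ref{thm:finite}]\label{thm:ifinite}
Fix integers $n\geq1$ and $\mu\geq0$.
\begin{itemize}
\item[(1)] Up to isomorphism of varieties, there are only finitely many conical symplectic varieties $X$ of dimension $2n$ which admit a projective symplectic resolution and satisfy $\mu(X)\leq\mu$.
\item[(2)] Up to analytic isomorphism, there are only finitely many germs of symplectic varieties with the same properties.
\end{itemize}
\end{theorem}

\begin{corollary}[cf.\ Corollary \ref{cor:finite}]
Fix the dimension.
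\begin{itemize}
\item[(1)] There are only finitely many conical symplectic resolutions with a given Namikawa--Weyl group, or with a given second Betti number.
\item[(2)] Small projective contractions of smooth symplectic varieties have only finitely many analytic types along their fibres.
\end{itemize}
\end{corollary}

The closest earlier results are the following. Namikawa \cite{Na4} proved finiteness when the degrees of the generators of $\C[X]$ are bounded. Xu and Zhuang proved boundedness of K-semistable cones whose volume is bounded from below (\cite{XZ1}), and showed that there are countably many symplectic singularities (\cite{XZ2}). We use these theorems, and our task is to verify their numerical hypotheses. Without such a hypothesis, finiteness was known for terminal singularities in dimension four (Wierzba--Wi\'sniewski \cite{WW}) and for isolated singularities in dimension at least four (Li--Li \cite{LL}; see also \cite{CMS}). In both cases the only model is the contraction of the zero section of $T^*\mathbb{P}^n$. There are also classifications inside particular families, such as \cite{Nag} and that of four-dimensional quiver varieties in \cite{LS}. To our knowledge, Theorem \ref{thm:ifinite} is new for $n=2$, $\mu\geq1$, and for all $n\geq3$.

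In section 3, we describe the universal Poisson deformation. For a hypertoric variety, it is built from a Lawrence toric variety, which is fibred in tori over an affine space. In general $X$ need not have any Hamiltonian torus action, in contrast with the setting of \cite{Na5}. Nevertheless, everything except a bounded part is fibred in tori.

\begin{theorem}[cf.\ Theorem \ref{thm:structure}]\label{thm:istructure}
Let $Y\to X$ be a conical symplectic resolution of dimension $2n$, with a suitably chosen conical structure. Let $\calX\to\A^2$ be the affinization of the universal Poisson deformation of $Y$, pulled back by a very general linear map $\A^2\to H^2(Y,\C)$. Then there is a factorization $\calX\to\calB\to\A^2$ such that the geometric generic fibre of $\calX\to\calB$ is an isotropic algebraic torus, and $\calB$ belongs to a bounded family of cones depending only on $n$.
\end{theorem}

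The torus may have finite monodromy, as for the integrable system of a Coulomb branch (\cite{BFN}, \cite{BF}). We obtain the fibration by rounding up the divisors of small log discrepancy at infinity. This device comes from the theory of complements, and we rely on Birkar's theorems \cite{Bi1}, \cite{Bi2}, \cite{Bi3}. The point special to our situation is that a primitive of the symplectic form has logarithmic poles along these divisors.

In section 4, we show that the torus degenerates along a unimodular hyperplane arrangement, and that parallel hyperplanes force singularities in codimension two. This extends Heller's bound to all symplectic resolutions.

\begin{theorem}[cf.\ Theorem \ref{thm:betti}]\label{thm:ibetti}
There is a constant $C(n)$ such that every conical symplectic resolution $Y\to X$ of dimension $2n$ satisfies
\[b_2(Y)\leq\binom{n+1}{2}\mu(X)+C(n),\qquad \rank\Cl(X)\leq C(n),\]
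and $X$ has at most $C(n)$ leaves of codimension two.
\end{theorem}

The coefficient $\binom{n+1}{2}$ is optimal (Example \ref{eg:sharp}). Finally, in section 5, we use these results to produce enough functions of bounded degree on $X$, and we deduce Theorem \ref{thm:ifinite}.

\section{Preliminary - cones, valuations and Poisson deformations}

We work over $\C$ and use the terminology of \cite{KM}. All symplectic resolutions are projective. Unless otherwise stated, \emph{bounded} means bounded in terms of $n$.

A \emph{cone} is a normal affine variety $\Spec R$ with a grading $R=\bigoplus_{e\geq0}R_e$, $R_0=\C$. We allow rational degrees, and for a conical symplectic variety we always rescale them so that $\deg\om=1$. The degree of an inhomogeneous element is its top degree. The \emph{volume} of a $k$-dimensional cone is $\lim_{e\to\infty}k!\,e^{-k}\dim R_{\leq e}$. \emph{Invariant} means $\C^*$-invariant.

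By a \emph{valuation} we mean a non-negative rational multiple of $\ord_E$, where $E$ is a prime divisor on some normal model. For a rational $p$-form $\eta$, let $\ord_E(\eta)$ be its order as a section of $\Om^p(\log E)$, as in \cite{XZ2}. This defines $v(\eta)$ for every valuation $v$. We say that $\eta$ is \emph{logarithmic} at $v$ if $v(\eta)\geq0$. The following facts are standard, and are checked in local coordinates.
\begin{itemize}
\item[(V1)] We have $v(\eta\wedge\eta')\geq v(\eta)+v(\eta')$ and $v(d\log g)\geq0$. If $\Om$ is a top form on $Z$ and $v$ has a centre on $Z$, then $v(\Om)$ is the log discrepancy of $v$ for $(Z,-\dv\Om)$.
\item[(V2)] The restriction of $v$ to a subfield is a valuation, and it takes the same values as $v$ on the forms of the subfield.
\item[(V3)] For a valuation $u$ of $K$ and $b\in\Q^r$, the \emph{Gauss extension} $u_b$ to $K(z_1,\ldots,z_r)$ is given by $u_b(\sum g_\lambda z^\lambda)=\min(u(g_\lambda)+\langle b,\lambda\rangle)$. A basis of the logarithmic $1$-forms at $u$, together with the $d\log z_i$, is a basis of the logarithmic $1$-forms at $u_b$.
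\item[(V4)] If $v$ is an invariant valuation of a cone and $s\in\Q$, then there is an invariant valuation $v+s\deg$ which takes the value $v(\eta)+s\deg\eta$ on every homogeneous function or form $\eta$.
\end{itemize}
Here (V4) follows from (V3) applied to the field of functions of degree zero. For a valuation $v$ of a cone $\Spec R$, let $\|v\|$ be the least number $s\geq0$ such that $v(g)\geq-s\deg g$ for all homogeneous $g\in R$. If $v$ is invariant, then $v+\|v\|\deg$ has a centre on the cone.

\begin{definition}
Let $\Delta$ be an invariant boundary on a cone $\Spec R$. The pair is \emph{$c$-balanced} if it is klt and $\lct(g)\geq c/\deg g$ for every non-constant homogeneous $g\in R$.
\end{definition}

We use the work of Xu and Zhuang in the following form.

\begin{theorem}[\cite{XZ1}, \cite{XZ2}]\label{thm:XZ}\leavevmode
\begin{itemize}
\item[(1)] There is $c=c(n)\in(0,1]$ such that every germ of a $2n$-dimensional symplectic variety is \'etale locally isomorphic to the vertex of a $c$-balanced conical symplectic variety. Every conical symplectic variety is isomorphic, as a variety, to a $c$-balanced one.
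\item[(2)] Fix $k$ and $a,c,c'>0$. Consider the $c$-balanced $k$-dimensional cones with boundary coefficients in $\{0,\frac12\}$ and volume at least $c'$, for which the valuation given by the grading has log discrepancy $a$. They form a bounded family. Their coordinate rings have a bounded number of homogeneous generators, whose degrees are at least $c$ and bounded from above, and have relations of bounded degree.
\end{itemize}
\end{theorem}
\begin{proof}
We explain how to read this off from the references. The volume ratio of a cone is its local volume divided by the normalized volume of the grading. By \cite[Lemmas 2.11, 2.12]{XZ1}, a lower bound for the volume ratio is equivalent to a lower bound for $c$.

(1) By \cite[Theorems 1.1, 1.2]{XZ2}, the germ is formally, hence \'etale locally, isomorphic to a K-semistable Fano cone with a symplectic form which is homogeneous for its torus (see also \cite[section 4.1]{Od}). A rational Reeb vector close to the K-semistable one has volume ratio at least $\frac12$. The second assertion holds because formally isomorphic conical symplectic varieties are isomorphic (\cite[Proposition 6.5]{XZ2}).

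(2) The volume ratio and the local volume are bounded from below. By \cite[Theorem 1.4]{XZ1}, the cones are fibres of finitely many families of klt singularities with a fibrewise torus action, and the grading comes from this torus. Take eigenfunctions $g_i$ which generate such a family. The thresholds $\lct(g_i)$ take finitely many values on the fibres, and $c\leq\deg g_i\leq a/\lct(g_i)$.
\end{proof}

Now let $X=\Spec R$ be a $c$-balanced conical symplectic variety of dimension $2n$, with $c=c(n)$, and let $\pi:Y\to X$ be a symplectic resolution. We recall the following from \cite{Na1}, \cite{Na3}. The universal Poisson deformation of $Y$ is a smooth, topologically trivial, $\C^*$-equivariant family over $H^2(Y,\C)=\Pic(Y)\otimes\C$. The symplectic form of the fibre over $\kappa$ has class $\kappa$. The affinization of the family is a flat deformation of $X$ with normal fibres. The affinization map is a symplectic resolution on each fibre, and it is an isomorphism outside finitely many rational hyperplanes.

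Choose $\kappa_1,\kappa_2\in\Pic(Y)\otimes\C$ whose coordinates in a basis of $\Pic(Y)_\Q$ are algebraically independent. Pulling back by $t=(t_1,t_2)\mapsto t_1\kappa_1+t_2\kappa_2$, we obtain
\[\calY\longrightarrow\calX=\Spec\calR\longrightarrow\A^2,\qquad \deg t_1=\deg t_2=1.\]
The first map is a small resolution, so we identify divisors on $\calY$ and on $\calX$. As in \cite{Na3}, we have $\Pic(\calY)_\Q=H^2(Y,\Q)$. We write $\om$ also for the relative symplectic form, and put
\[\tau=dt_1\wedge dt_2,\qquad\Om=\om^n\wedge\tau,\qquad a=\deg\Om=n+2.\]
The form $\Om$ trivializes the canonical sheaves of $\calY$ and $\calX$.

For $\rho\in H_2:=H_2(Y,\Q)$, put $\rho(t)=t_1\rho(\kappa_1)+t_2\rho(\kappa_2)$. Our choice gives the following.
\begin{itemize}
\item[(G)] If $\rho_1,\ldots,\rho_s\in H_2$ are linearly independent, then the $2s$ coefficients of $\rho_1(t),\ldots,\rho_s(t)$ are algebraically independent over $\Q$.
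\end{itemize}

For a leaf $S\subset X$ of codimension two, let $V_S\subset H_2$ be spanned by the curves over a point of $S$. Curves in the same exceptional prime divisor have the same class, and the intersection matrix between these classes and the exceptional divisors is nonsingular. Hence the sum of the $V_S$ is direct, and its codimension is $\rank\Cl(X)$. Moreover, $\dim V_S$ is the number of monodromy orbits on the Dynkin diagram of $S$, and $\sum\dim V_S$ is the rank of the Namikawa--Weyl group (\cite{Na2}).

\begin{lemma}\label{lem:complement}
The cone $\calX$ is $c$-balanced. Moreover, there are an integer $\nu=\nu(n)$ and a homogeneous $f\in\calR$ of degree $\nu n$ such that
\begin{equation}\label{eq:complement}
v(\Om)\geq v(l)+v(l')+v(f)/\nu
\end{equation}
for every valuation $v$ of $\C(\calX)$ and every basis $l,l'$ of the linear forms in $t$.
\end{lemma}
\begin{proof}
Let $g\in\calR$ be homogeneous and $s=c/\deg g$. Write $g=t_1^ig'$ and $g'|_{t_1=0}=t_2^jg''$ with $g''|_X\neq0$. Then $si,sj\leq1$, and $(X,s\dv g'')$ is lc. Applying inversion of adjunction \cite{Ka} twice, we see that $(\calX,s\dv g)$ is lc near the vertex, hence everywhere.

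The orbifold $\Proj R$ is a log Fano pair with standard coefficients (\cite[Lemma 2.1]{Na4}). By \cite[Theorem 1.7]{Bi1}, it has a monotone $\nu$-complement with $\nu=\nu(n)$. On the cone, this is a homogeneous function of degree $\nu n$ whose log canonical threshold is $1/\nu$. Let $f\in\calR$ be a homogeneous lift. By inversion of adjunction, \eqref{eq:complement} holds for all $v$ centred on $\calX$. The two sides change equally under the shift (V4), so it holds for all invariant $v$. It then holds for all $v$, since it can be tested on the divisors of an equivariant log resolution of a compactification of $\calX$.
\end{proof}

Next we construct a primitive of $\om$. Choose a linear map $L\mapsto D(L)$ which represents each $L\in\Pic(\calY)_\Q$ by an invariant $\Q$-divisor. For a prime divisor $E$, let $\rho_E\in H_2$ be the linear form which gives the coefficient of $E$ in $D(L)$. Almost all $\rho_E$ are zero.

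\begin{lemma}\label{lem:theta}
There is a rational relative $1$-form $\theta$ on $\calY$ over $\A^2$, homogeneous of degree $1$, such that $d\theta=\om$ and $\theta-\sum_E\rho_E(t)\,d\log q_E$ is regular wherever the $q_E$ are local equations of the $E$.
\end{lemma}
\begin{proof}
The relative de Rham cohomology groups of $\calY/\A^2$ are graded $\C[t]$-modules with degrees bounded from below. The Gauss--Manin operators $\partial/\partial t_i$ lower the degree, so they are locally nilpotent. Hence these modules are free, and their formation commutes with base change. The class of $\om$ and the Chern class of $\sum\rho_E(t)E$ agree on every fibre, so they are equal. (We normalize Chern classes to be given by the \v{C}ech cocycles $d\log$ of the transition functions, with the sign required in the statement.) Since $H^1(\calY,\calO)=0$, the two classes are already equal in $\mathbb{H}^2(\calY,\Om^{\geq1}_{\calY/\A^2})$. Thus, on an invariant affine cover with homogeneous local equations, there are regular $1$-forms $\theta_\alpha$ with $d\theta_\alpha=\om$ such that the forms $\theta_\alpha+\sum\rho_E(t)\,d\log q_{E,\alpha}$ glue. Take the component of degree $1$.
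\end{proof}

\section{The universal Poisson deformation space of symplectic resolutions}

In this section, we construct the fibration $\calX\to\calB$, show that its generic fibre is a torus, and then bound its base. We begin with a consequence of Birkar's results.

\begin{lemma}\label{lem:iitaka}
Let $Z$ be a projective $\Q$-factorial $\vep$-lc variety of Fano type. Let $Q$ be an effective nef integral divisor, and let $Z\to Z_0$ be the contraction defined by $Q$. Then $H^0(Z,mQ)$ generates the field $\C(Z_0)$, for some $m$ depending only on $\dim Z$ and $\vep$.
\end{lemma}
\begin{proof}
If $Q$ is big, then $|mQ|$ is birational for such an $m$ by \cite[Theorem 1.1]{Bi2}, because $Q-K_Z$ is big. Otherwise, a $K_Z$-MMP over $Z_0$ ends with a Mori fibre space $Z'\to Z_1$. Here $Z'$ is $\vep$-lc, and $Z_1$ is $\Q$-factorial and of Fano type. By \cite[Theorem 1.1, Corollary 1.2]{Bi3}, there is $\vep_1>0$, depending only on $\dim Z$ and $\vep$, such that $Z_1$ is $\vep_1$-lc and the fibres over points of codimension one have multiplicities at most $1/\vep_1$. The transform of $Q$ on $Z'$ is integral, and it is the pull-back of an effective nef $\Q$-divisor $Q_1$ on $Z_1$. Hence $\lceil1/\vep_1\rceil!\,Q_1$ is integral, and we conclude by induction on the dimension.
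\end{proof}

Let $0<\vep\leq1/(2\nu)$. We will fix $\vep$ in terms of $n$ in the proof of Theorem \ref{thm:structure}.

\begin{proposition}\label{prop:fibration}
There are a $\Q$-factorial variety $Z^\circ$ birational to $\calX$, a reduced divisor $\Theta$ on $Z^\circ$, and a projective contraction $Z^\circ\to\calB_0$ onto an affine variety, with the following properties. Put $K=\C(\calB_0)$.
\begin{itemize}
\item[(1)] $Z^\circ\setminus\Theta$ contains the smooth locus of $\calX$ and has the same prime divisors as $\calX$. The valuation $v$ of each component of $\Theta$ is invariant, and satisfies $v(\Om)=0$ and $a\|v\|<\vep$.
\item[(2)] $t_1$ and $t_2$ are regular on $Z^\circ$, and $(Z^\circ,\Theta+\dv l)$ is lc for every nonzero linear form $l$ in $t$.
\item[(3)] $\calA:=\calR\cap K$ is a finitely generated normal graded algebra. The field $K$ is generated by homogeneous elements of $\calA$ whose degrees are bounded in terms of $n$ and $\vep$.
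\end{itemize}
\end{proposition}
\begin{proof}
Let $\frac1\ell\Z$ be the group generated by the degrees of $\calR$. Let $\overline\calX=\Proj\calR[x_0]$ with $\deg x_0=1/\ell$, and let $D_\infty$ be the divisor at infinity. Then $\ord_{D_\infty}=-\ell\deg$, $\dv\Om=-(a\ell+1)D_\infty$, and $v(D_\infty)=\|v\|/\ell$. Hence the log discrepancy of $v$ on $\overline\calX$ is
\[A(v)=v(\Om)+(a+1/\ell)\|v\|.\]
By \eqref{eq:complement} we have $v(\Om)\geq-a\|v\|$, so $\overline\calX$ is a klt Fano variety.

Let $\mathcal V$ consist of $D_\infty$ and the exceptional divisors with $A<\vep$. This set is finite, so its members are invariant. They are centred in $D_\infty$, because $\calX$ is canonical. Let $v=\ord_E$ with $E\in\mathcal V$. The integer $v(\Om)$ is less than $1$, so $v(\Om)\leq0$. Also
\[0\leq v(\Om)-v(t_1t_2)-v(f)/\nu\leq v(\Om)+a\|v\|<1/\nu.\]
The second term lies in $\frac1\nu\Z$, so
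\begin{equation}\label{eq:lcplace}
v(\Om)=v(t_1t_2)+v(f)/\nu.
\end{equation}

By \cite[Corollary 1.4.3]{BCHM}, there is a $\Q$-factorial model of $\overline\calX$ whose exceptional divisors are exactly those in $\mathcal V$. It is of Fano type. On it, consider the effective integral divisor
\[Q=-\sum_{E\in\mathcal V}\ord_E(\Om)\,E.\]
By \eqref{eq:lcplace}, the divisor $Q+\dv(t_1t_2)+\frac1\nu\dv f$ is effective and has no component in $\mathcal V$. Thus $Q$ is movable, and a $Q$-MMP consists of flips of curves in $\Supp Q$. It ends with a $\Q$-factorial variety $Z$ of Fano type on which $Q$ is semiample.

We claim that $Z$ is $\vep$-lc. Let $\Lambda$ be $\frac1j$ times a general member of $|-jK_{\overline\calX}|$, for $j$ large and divisible. A divisor centred in $\Supp\Lambda$ has log discrepancy at least $1-\frac1j$ for $(\overline\calX,\Lambda)$. So every divisor with log discrepancy less than $\vep$ for this pair lies in $\mathcal V$. The pair is Calabi--Yau, and its crepant transform on $Z$ has an effective boundary. The claim follows.

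Let $Z\to Z_0$ be the contraction defined by $Q$. Then $Q$ is the pull-back of an effective ample $\Q$-divisor. Let $\calB_0\subset Z_0$ be its complement, let $Z^\circ=Z\setminus\Supp Q$, and let $\Theta$ be the sum of the members of $\mathcal V$ which meet $Z^\circ$. Then (1) holds. For a component $v$ of $\Theta$, the integers $v(t_i)$ and $v(f)$ are greater than $-1$, by the bound on $\|v\|$. So $t_i$ and $f$ are regular on $Z^\circ$. Since $\dv\Om=-\Theta$ on $Z^\circ$, (2) follows from \eqref{eq:complement}.

The space $H^0(Z,mQ)$ is a graded subspace of $\calR_{\leq am}$, because $D_\infty$ has coefficient $a\ell$ in $Q$. Hence Lemma \ref{lem:iitaka} gives the generators of $K$. Finally, $\calA=\bigcup_jH^0(Z,j\Theta')$, where $\Theta'$ is the sum of the members of $\mathcal V$ which do not dominate $Z_0$. This algebra is finitely generated since $Z$ is of Fano type.
\end{proof}

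We put $\calB=\Spec\calA$. A divisor on $\calX$ is \emph{vertical} if it does not dominate $\calB$.

\begin{lemma}\label{lem:log}
The form $\om^{n-1}\wedge\tau$ is logarithmic along $\Theta$. For $\theta$ as in Lemma \ref{lem:theta}, we have $w(\theta\wedge\tau)\geq w(l)$ for every valuation $w$ centred on $Z^\circ$ and every nonzero linear form $l$ in $t$.
\end{lemma}
\begin{proof}
Let $\eta$ be $\om^{n-1}\wedge\tau$ or $\theta\wedge\tau$. It has degree at most $a$, and it is logarithmic at every valuation centred on $\calY$. For a component $v$ of $\Theta$, apply this to $v+\|v\|\deg$. We get $v(\eta)\geq-a\|v\|>-1$, so $v(\eta)\geq0$.

Near the centre of $w$, choose local equations $q_E$, with rational exponents, for the closures of the divisors $E$ in $Z^\circ$. The form
\[\Bigl(\theta-\sum\rho_E(t)\,d\log q_E\Bigr)\wedge\tau/l\]
is logarithmic along the components of $\Theta+\dv l$, and is regular along all other prime divisors. Reflexive logarithmic forms on an lc pair are logarithmic on every log resolution (\cite[Theorem 1.5]{GKKP}). So this form is logarithmic at $w$. The same is true of each $\rho_E(t)\,d\log q_E\wedge\tau/l$ by (V1).
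\end{proof}

\begin{proposition}\label{prop:torus}
The geometric generic fibre of $\calX\to\calB$ is an isotropic algebraic torus. The geometric generic fibre of $(Z^\circ,\Theta)\to\calB_0$ is a toric compactification of it.
\end{proposition}
\begin{proof}
Let $(\Phi,\partial)$ be the geometric generic fibre of $(Z^\circ,\Theta)$, and let $r=\dim\Phi$. The fibre $\Phi^\circ$ of $\calX$ is smooth, because $t_1,t_2\in K$. It is affine, and its complement in $\Phi\setminus\partial$ has codimension at least two. Hence $\Phi^\circ=\Phi\setminus\partial$. The form $\Om$ induces a top form $\Om_\Phi$ on $\Phi$ with divisor $-\partial$, which is logarithmic at every valuation.

By Lemma \ref{lem:log}, the restriction of $\theta$ is a logarithmic $1$-form on a smooth projective model of $\Phi$. Such forms are closed, so $\Phi^\circ$ is isotropic.

For $g\in K$, the Hamiltonian vector field $\xi_g$ satisfies $\iota_{\xi_g}\Om=\pm n\,dg\wedge\om^{n-1}\wedge\tau$. By Lemma \ref{lem:log}, it is a logarithmic vector field along the horizontal components of $\Theta$. For $g'\in K$, the function $\xi_g(g')$ is therefore regular on $\Phi$, and so lies in $K$. Thus $K$ is a Poisson subfield. Let $\mathfrak a\subset\Om^1_{K/\C(t)}$ be the kernel of its Poisson tensor.

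Since $\Phi^\circ$ is isotropic, each of its tangent vectors is $\om$-dual to a covector pulled back from the base. Such a covector is dual to a vertical vector exactly when it lies in $\mathfrak a\otimes\overline K$. Hence a basis of $\mathfrak a$ gives $r$ logarithmic vector fields on $(\Phi,\partial)$ which trivialize the tangent bundle of $\Phi^\circ$. They commute, because near a general point of the base $\mathfrak a$ is spanned by the differentials of local analytic Casimir functions. Their contraction with $\Om_\Phi$ is a nonzero constant. So they form a basis of the logarithmic tangent sheaf in codimension one, and hence a basis of the Lie algebra of $T=\mathrm{Aut}^0(\Phi,\partial)$.

It follows that $T$ is commutative and acts simply transitively on $\Phi^\circ$. As $\Phi^\circ$ is affine, $T$ is a product of a torus and a vector group. The vector group is trivial, since a variety with a factor $\A^1$ has no nowhere vanishing top form which is logarithmic at infinity.
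\end{proof}

Let $M$ and $N$ be the character and cocharacter lattices of $T$. Their rank $r$ is at most $n$. The Galois group of $K$ acts on $M$ through a finite group $\Gamma\subset GL_r(\Z)$, whose order is bounded by Minkowski's theorem. Let $\wt K/K$ be the corresponding extension. By Hilbert's Theorem 90,
\[\calR\otimes_\calA\wt K=\wt K[z_1^{\pm1},\ldots,z_r^{\pm1}].\]
Let $\wt\calR$ be the integral closure of $\calR$ in this ring. Then $\wt\calA=\wt\calR\cap\wt K$ is the integral closure of $\calA$ in $\wt K$. The extension $\wt K/K$ is canonically defined, so its branch locus is invariant and a finite cover of $\C^*$ acts on $\wt K$. This connected group acts trivially on $M$, and we choose the $z_i$ to be homogeneous. For $b\in N$, let $\xi_b$ be the $\wt K$-derivation with $\xi_b(z^\lambda)=\langle b,\lambda\rangle z^\lambda$.

An effective divisor on $\calY$ is the zero locus of a section of a linearized line bundle. We call the zero divisor of the top homogeneous component of this section its \emph{leading part}. The leading part is invariant, is linearly equivalent to the given divisor, and depends additively on it. The generic fibre of $\calX\to\calB$ has torsion Picard group, so $\Pic(\calY)_\Q$ is spanned by components of divisors of elements of $\calA$. Passing to leading parts, we see that it is spanned by invariant vertical divisors. \emph{From now on we take all $D(L)$ to be vertical}, and let $\theta$ be the corresponding form.

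\begin{lemma}\label{lem:action}
We have $\theta=\sum_ih_i\,d\log z_i+\theta_\calB$, where $\theta_\calB\in\Om^1_{\wt K/\C(t)}$ and the $h_i\in\wt\calA$ are homogeneous of degree $1$. The functions $h_1,\ldots,h_r,t_1,t_2$ are algebraically independent.
\end{lemma}
\begin{proof}
The form $\theta$ is regular along $\Phi^\circ$ and logarithmic along $\partial$. Hence its coefficients, with respect to the $d\log z_i$ and a basis of $\Om^1_{\wt K/\C(t)}$, are regular on $\Phi$. So they lie in $\wt K$. The degree of $h_i$ is that of $\theta$. Since
\begin{equation}\label{eq:omega}
\om=\sum dh_i\wedge d\log z_i+d\theta_\calB
\end{equation}
is nondegenerate, the relative differentials $dh_i$ are independent.

It remains to prove that $h_i$ is integral over $\calR$. By homogeneity, it suffices to check this along each invariant vertical prime divisor $E$ of $\calX$. Either $E$ dominates $\A^2$, or $E=\dv l$ for a linear form $l$. In both cases there is $l$ with $\ord_E(\tau)=\ord_E(l)$. Let $u$ be an extension of $\ord_E|_K$ to $\wt K$. Its Gauss extension $u_0$ has a centre on $Z^\circ$, because $Z^\circ\to\calB_0$ is proper. By Lemma \ref{lem:log} and (V3), we get $u(h_i\tau)\geq u(l)$. Hence $u(h_i)\geq0$.
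\end{proof}

Put $h_b=\iota_{\xi_b}\theta$ for $b\in N$. The map $b\mapsto h_b$ is linear, injective and $\Gamma$-equivariant, and $\xi_b=\pm\{h_b,-\}$ by \eqref{eq:omega}. Choose $b$ with trivial stabilizer in $\Gamma$, so that $\wt K=K(h_b)$, and let $\delta\in\calA$ be the discriminant of $h_b$. It is homogeneous of degree at most $|\Gamma|^2$. The extensions $\wt\calA/\calA$ and $\wt\calR/\calR$ are \'etale where $\delta\neq0$.

The torus $T$ need not act on $\wt\calR$. The next lemma shows that it nearly does.

\begin{lemma}\label{lem:approx}
There is a constant $C_1$, depending on $n$ but not on $\vep$, with the following property. For every homogeneous $g=\sum g_\lambda z^\lambda\in\calR$, there is an integer $0\leq j\leq C_1\vep\deg g$ such that $\delta^jg_\lambda z^\lambda\in\wt\calR$ for all $\lambda$.
\end{lemma}
\begin{proof}
Let $v_b$ be the Gauss extension of the trivial valuation of $\wt K$ with weight $b$, and put $\|b\|=\|v_b\|$. This function is sublinear and $\Gamma$-invariant.

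We first compare $\|b\|$ and $\|-b\|$. Suppose that $b$ is fixed by $\Gamma$. Then $h_b\in\calR$, so $\xi_b$ preserves $\calR$ and its grading. The valuation $w=v_b+\|b\|\deg$ is centred on $\calX$, and $w(\Om)=a\|b\|$. If $g\in\calR$ is homogeneous and $\xi_bg=kg$, then
\[k\leq w(g)\leq(a/c)\|b\|\deg g,\]
because $\calX$ is $c$-balanced. Thus $\|-b\|\leq(a/c)\|b\|$. For a general $b$, write $-b=-\sum_\gamma\gamma b+\sum_{\gamma\neq1}\gamma b$. This gives $\|-b\|\leq C_0\|b\|$ with $C_0=|\Gamma|(a/c+1)$.

The components of $\partial$ are given by valuations $v_b$ with $\|b\|<\vep$, and these $b$ span $N_\Q$. Choose a basis $b_1,\ldots,b_r$ among them. Every $\lambda$ which occurs in $g$ satisfies $|\langle b_i,\lambda\rangle|\leq C_0\vep\deg g$. By Lagrange interpolation, $g_\lambda z^\lambda$ is obtained by applying to $g$ a polynomial in $\xi_{b_1},\ldots,\xi_{b_r}$ of degree at most $2rC_0\vep\deg g$.

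A vector field which vanishes on the branch divisor lifts to the cover in codimension one. Hence $\delta^2\{-,-\}$ preserves $\wt\calR$, and so does $\delta^2\xi_b$. Since $\xi_b\delta=0$, we can take for $C_1$ any bound for $4nC_0$.
\end{proof}

By \eqref{eq:omega}, we can write $\Om=\Om_\calB\wedge d\log z_1\wedge\cdots\wedge d\log z_r$, where $\Om_\calB$ is a top form of $\wt K$ of degree $a$. The group $\Gamma$ acts on $\Om_\calB$ by signs. So $\Om_\calB^{\otimes2}$ is defined on $\calB$, and we put $\Delta=-\frac12\dv\Om_\calB^{\otimes2}$. By (V1) and (V2), every vertical prime divisor $E$ of $\calX$ satisfies
\begin{equation}\label{eq:discrepancy}
\ord_E(\Om_\calB)\leq\ord_E(\Om)=1.
\end{equation}
We now come to the main result of this section.

\begin{theorem}\label{thm:structure}
If $\vep=\vep(n)$ is small enough, then $(\calB,\Delta)$ is $(c/2)$-balanced and belongs to a bounded family of cones as in Theorem \ref{thm:XZ}~(2). Thus $\calX\to\calB$ is generically an isotropic torus fibration over a bounded base.
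\end{theorem}
\begin{proof}
The Krull ring $\calA$ is the intersection of the valuation rings of the $\ord_E|_K$. So each prime divisor of $\calB$ is given by a multiple of one of these valuations, and $\Delta\geq0$ by \eqref{eq:discrepancy}.

Let $u$ be a nontrivial invariant valuation centred on $\calB$, and extend it to $\wt K$. The function
\[\varphi(\lambda)=\inf\{u(g)\mid g\in\wt K,\ gz^\lambda\in\wt\calR\}\]
on $M$ is subadditive and finite, with $\varphi(0)=0$. Applying the Hahn--Banach theorem to its homogenization, we find $b\in N_\R$ with $\varphi(\lambda)+\langle b,\lambda\rangle\geq0$ for all $\lambda$. By Lemma \ref{lem:approx}, the valuation
\[w=u_b+s\deg,\qquad s=C_1\vep\,u(\delta),\]
is non-negative on $\calR$. (If $b$ is irrational, we approximate it by rational vectors. This increases $s$ by an arbitrarily small amount.) We have $w(\Om)=u(\Om_\calB)+as$. Since $\calX$ is $c$-balanced, every homogeneous $g\in\calA$ satisfies
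\[u(g)\leq w(g)\leq c^{-1}\deg g\cdot(u(\Om_\calB)+as).\]
Fix $\vep$ so small that $aC_1\vep|\Gamma|^2\leq c/2$ for all possible $\Gamma$. Taking $g=\delta$, we get $as\leq\frac12(u(\Om_\calB)+as)$, that is, $as\leq u(\Om_\calB)$. Therefore
\[u(g)\leq2c^{-1}\deg g\cdot u(\Om_\calB).\]
In particular $u(\Om_\calB)>0$. So $(\calB,\Delta)$ is klt and $(c/2)$-balanced, and the coefficients of $\Delta$ are $0$ or $\frac12$.

By Proposition \ref{prop:fibration}~(3), $\calA$ contains $\dim\calB$ algebraically independent homogeneous elements of bounded degree. Hence its volume is bounded from below, and Theorem \ref{thm:XZ}~(2) applies.
\end{proof}

\section{Counting divisor classes on symplectic resolutions}

In this section, we study where the torus degenerates and prove Theorem \ref{thm:ibetti}. We first record what the boundedness of $\calB$ gives. The elements $t_i$, $\delta$ and the coefficients of the characteristic polynomials of the $h_i$ have bounded degree. So they also vary in finitely many algebraic families. By Noetherian induction, we find a resolution $\calB'\to\calB$ and an element $G\in\calA$ of bounded degree such that $U=\{G\neq0\}\subset\calB$ has the following properties.
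\begin{itemize}
\item[(B1)] Every divisor with log discrepancy at most $1$ for $(\calB,\Delta)$ appears on $\calB'$. The map $\calB'\to\calB$ is an isomorphism over $U$, and the number $\beta$ of prime divisors in $\calB'\setminus U$ is bounded.
\item[(B2)] $\Pic(U)=0$, and $\delta$ and $\Om_\calB^{\otimes2}$ have neither zeros nor poles on $U$.
\item[(B3)] On the \'etale cover $\wt U=\Spec\wt\calA[G^{-1}]$, the map $\psi=(h,t):\wt U\to\A^{r+2}$ is smooth. Both $\wt U$ and $\psi$ are defined over an algebraically closed field $k_0\subset\C$ of bounded transcendence degree.
\end{itemize}
For (B1) we use \cite[Proposition 2.36]{KM} on the generic fibre of each family. For (B2), note that $\calB$ is rationally connected, since it is dominated by the klt Fano variety $\overline\calX$. In a smooth projective family of rationally connected varieties, $\Pic=H^2(-,\Z)$ is locally constant. So generators of the Picard group of the geometric generic fibre spread out to generators on the closed fibres, and we remove them.

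Let $E$ be a vertical prime divisor of $\calX$. By \eqref{eq:discrepancy} and (B1), we have $\ord_E|_K=m_E\ord_P$ for a prime divisor $P$ of $\calB'$ and an integer $m_E\geq1$. We say that $E$ lies over $P$. If $P$ meets $U$, then $m_E=1$ by \eqref{eq:discrepancy} and (B2).

Fix an extension $u$ of $\ord_P$ to $\wt K$. Let $w$ be a common extension of $u$ and $\ord_E/m_E$ to $\wt K(z)$, and define $b_w\in N_\Q$ by $\langle b_w,\lambda\rangle=w(z^\lambda)$.

\begin{lemma}\label{lem:residue}
If $P$ dominates $\A^2$, then the class of $\rho_E(t)/m_E-h_{b_w}$ in the residue field of $u$ does not depend on $E$ and $w$.
\end{lemma}
\begin{proof}
The valuation $w$ is trivial on $\C(t)$. A relative $1$-form which is logarithmic at $w$ has a residue, characterized by $\res_w(g\,d\log q)=w(q)\overline g$. This is compatible with restriction to subfields. Lemma \ref{lem:theta} gives $\res_w\theta=\rho_E(t)/m_E$. By Lemma \ref{lem:action}, the class in question is $\res_u\theta_\calB$.
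\end{proof}

Let $\Lambda_U\subset H_2$ be spanned by the differences $\rho_E-\rho_{E'}$, where $E$ and $E'$ lie over the same divisor of $U$.

\begin{lemma}\label{lem:codim}
The codimension of $\Lambda_U$ in $H_2$ is at most $(r+1)\beta$.
\end{lemma}
\begin{proof}
For a prime divisor $P$ of $\calB'$, let $\Lambda_P$ be spanned by the $\rho_E/m_E-\rho_{E'}/m_{E'}$ with $E,E'$ over $P$. The map $\rho\mapsto\rho(t)$ is injective by (G). So Lemma \ref{lem:residue} gives $\dim\Lambda_P\leq r$ if $P$ dominates $\A^2$. Otherwise $\Lambda_P=0$, since the preimage in $\calX$ of an irreducible curve in $\A^2$ is irreducible. Thus $\Lambda_U$ has codimension at most $r\beta$ in $\sum_P\Lambda_P$.

The map $P\mapsto\sum m_EE$, where $E$ runs over the divisors over $P$, takes principal divisors to principal divisors. If $L$ is annihilated by all $\Lambda_P$, then $D(L)$ lies in its image. Hence $\sum_P\Lambda_P$ has codimension at most $\rank\Pic(\calB')\leq\beta$.
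\end{proof}

Put $\wt\calX=\Spec\wt\calR[G^{-1}]$, which is \'etale over $\calX$. The vector fields $\xi_b$ are regular on $\wt\calX$. So $T$ acts on $\wt\calX$, with quotient $\wt U$.

\begin{definition}
A \emph{node} is a prime divisor $\wt P\subset\wt U$, together with an ordered pair of distinct prime divisors $\wt E,\wt E'\subset\wt\calX$ over it. Let $w,w'$ be their valuations, and let $E,E'$ be their images in $\calX$. We attach to the node
\[b=b_w-b_{w'}\in N,\qquad\rho=\rho_E-\rho_{E'}\in H_2,\qquad\Pi=\{h_b=\rho(t)\}\subset\A^{r+2}.\]
\end{definition}

The model is the pair of divisors $\{z_i=0\}$, $\{w_i=0\}$ in a Lawrence toric variety.

\begin{lemma}\label{lem:node}\leavevmode
\begin{itemize}
\item[(1)] Every node satisfies $b\neq0$ and $\wt P\subset\psi^{-1}(\Pi)$.
\item[(2)] Consider nodes whose divisors $\wt P_1,\ldots,\wt P_s$ are distinct and pass through $y\in\wt U$. If $\wt\calX$ is smooth along the closed orbit over $y$, then $b_1,\ldots,b_s$ is part of a basis of $N$.
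\item[(3)] Consider two nodes with $b_1=b_2$, $\rho_1\neq\rho_2$ and $\wt P_i=\psi^{-1}(\Pi_i)$. If $\wt P_1$ and $\wt P_2$ meet, then $\rho_1-\rho_2\in V_S$ for some leaf $S$ of codimension two.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Vertical divisors are $T$-stable, so their valuations are determined by their values on the functions $gz^\lambda$. Hence $b\neq0$. The image in $\wt U$ of a closed $T$-stable set is closed. So $\wt E$ and $\wt E'$ both contain the closed orbit over each point of $\wt P$. If $\wt P$ mapped into a curve in $\A^2$, then the fibres of $\wt\calX$ over this curve would have two components which meet, contrary to their normality. Thus $\wt P$ dominates $\A^2$, and Lemma \ref{lem:residue} applies.

(2) Let $x$ be a point of the closed orbit. All $\wt E_i$ and $\wt E'_i$ pass through $x$. The ideal of $\wt E_j$ is generated by $T$-eigenfunctions, and it is principal at $x$. So it is generated at $x$ by one eigenfunction $gz^{\lambda_j}$. Comparing its orders along $\wt E_i$ and $\wt E'_i$, we get $\langle b_i,\lambda_j\rangle=1$ for $i=j$, and $\langle b_i,\lambda_j\rangle=0$ for $i\neq j$.

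(3) Since $\psi$ is smooth, a component of $\wt P_1\cap\wt P_2$ has dimension $2n-r$ and dominates $\Pi_1\cap\Pi_2$. Let $y$ be a general point of it. By (2), the closed orbit over $y$ lies in $\Sing\wt\calX$. The hyperplane of any node through $y$ contains $\Pi_1\cap\Pi_2$, so its vector is proportional to $b_1$. Therefore, if $\langle b_1,\lambda\rangle=0$, then $\dv z^\lambda$ is the pull-back of a divisor near $y$, and some $gz^\lambda$ is a unit along the fibre over $y$. It follows that the closed orbit has dimension at least $r-1$.

Thus $\Sing\calX$ has a component $\Sigma$ of dimension $2n-1$ which dominates the line $\{\rho_1(t)=\rho_2(t)\}$. As $\Sigma$ is invariant, $\Sigma\cap X$ has dimension $2n-2$. So it contains a leaf $S$ of codimension two. Take $x\in S$ and a nearby point $x'\in\Sigma$ with $t'=t(x')\neq0$. The fibre of $\calY\to\calX$ over $x'$ contains a complete curve. Its class $\rho'$ is nonzero, and it lies in $V_S$, because $\pi^{-1}(x)$ is a deformation retract of a neighbourhood in $\calY$. The symplectic form vanishes on the curve, so $\rho'(t')=0$. Also $(\rho_1-\rho_2)(t')=0$. By (G), $\rho_1-\rho_2$ is proportional to $\rho'$.
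\end{proof}

\begin{theorem}\label{thm:betti}
There is a set of at most $\binom{n+1}{2}$ leaves of codimension two such that the sum of the corresponding $V_S$ has bounded codimension in $H_2$. Consequently, Theorem \ref{thm:ibetti} holds.
\end{theorem}
\begin{proof}
Choose nodes whose classes $\rho_i$ form a basis of $\Lambda_U$. Discard at most $\mathrm{trdeg}\,k_0$ of them so that, by (G), the coefficients of the remaining $\rho_i(t)$ are algebraically independent over $k_0$. We draw two consequences.

First, $\psi^{-1}(\Pi_i)$ is the generic member of the linear system spanned by $h_{b_i},t_1,t_2$. This system has no fixed component and maps $\wt U$ dominantly to $\mathbb{P}^2$. By Bertini's theorem $\psi^{-1}(\Pi_i)$ is irreducible, so it equals $\wt P_i$.

Second, let $I$ be a set of indices for which the $b_i$ are linearly independent, or a pair of indices with $b_i=b_j$. We claim that the $\wt P_i$ $(i\in I)$ have a common point. Consider the variety of tuples $(p,(l_i)_{i\in I})$, where $p\in\A^{r+2}$, $t(p)\neq0$, and $l_i$ is a linear form in $t$ with $h_{b_i}(p)=l_i(p)$. It is an affine space bundle over $\{t\neq0\}$, so it is irreducible. In both cases it dominates the space of all $(l_i)$. The tuple $(\rho_i(t))$ is generic over $k_0$. Hence $\bigcap_{i\in I}\Pi_i$ meets the open set $\psi(\wt U)$, as claimed.

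If the $b_i$ $(i\in I)$ are independent, then $\bigcap_{i\in I}\wt P_i$ dominates $\A^2$. So it has a point over which $\wt\calX$ is smooth. By Lemma \ref{lem:node}~(2), every independent subset of the $b_i$ is therefore part of a basis of $N$. Heller's theorem \cite{He} says that such a unimodular system of rank at most $r$ has at most $\binom{r+1}{2}$ elements up to sign.

Interchanging $\wt E_i$ and $\wt E'_i$ where necessary, we may assume that parallel vectors $b_i$ are equal. This divides the indices into at most $\binom{n+1}{2}$ classes. Within one class, each $\rho_i-\rho_j$ lies in some $V_S$ by Lemma \ref{lem:node}~(3). The sum of the $V_S$ is direct, and $(\rho_i-\rho_j)+(\rho_j-\rho_k)=\rho_i-\rho_k$. So the same leaf $S$ serves for the whole class. Thus $\Lambda_U$ is contained in the span of these $V_S$, of one $\rho_i$ from each class, and of the discarded $\rho_i$. Lemma \ref{lem:codim} now gives the first assertion.

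By Theorem \ref{thm:XZ}~(1), it suffices to prove Theorem \ref{thm:ibetti} for $c$-balanced $X$. It follows from the first assertion, since $1\leq\dim V_S\leq\mu(X)$, and the direct sum of all the $V_S$ has codimension $\rank\Cl(X)$.
\end{proof}

\begin{example}\label{eg:sharp}
Take the hypertoric variety whose Gale dual configuration consists of the positive roots of type $A_n$, each repeated $\mu+1$ times. By \cite{Nag}, it has dimension $2n$, $\mu(X)=\mu$ and $b_2(Y)=\binom{n+1}{2}(\mu+1)-n$. So the coefficient in Theorem \ref{thm:ibetti} cannot be improved.
\end{example}

\section{Finiteness of symplectic resolutions}

In this section, we assume that $\mu(X)\leq\mu$, and \emph{bounded} means bounded in terms of $n$ and $\mu$. By Theorem \ref{thm:betti}, $b_2=b_2(Y)$ is bounded. Put $d=\dim\calY=2n+2$.

\begin{lemma}\label{lem:ample}
There are a homogeneous $F\in\calR$ of bounded degree and an ample invariant divisor $L$ on $\calY$ with $-\dv F\leq L\leq\dv F$.
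\end{lemma}
\begin{proof}
The vertical prime divisors span $\Pic(\calY)_\Q$. Let $E$ be one of them, lying over a divisor $P$ of $U$. If $E$ is the only divisor over $P$, then it is linearly equivalent to a combination of components of $\dv G$, because $\Pic(U)=0$. Otherwise, by Lemma \ref{lem:node}~(1), it is a component of the divisor of the norm of some $h_b-\rho(t)$. This norm is a nonzero element of $\calA$ of degree $|\Gamma|$.

Multiply $G$ by at most $b_2$ such norms, so that the components of the product span $\Pic(\calY)_\Q$. Let $F$ be the top homogeneous component of the product. Taking leading parts, we see that the components of $\dv F=\sum m_iD_i$ also span. We may assume that $D_1,\ldots,D_{b_2}$ is a basis, and that $F$ is not constant.

The cone of curves of $\calY$ over $\calX$ is polyhedral, by the cone theorem. Fix an extremal ray, and let $D^-$ be the sum of those $m_iD_i$ which are negative on it. We have $D^-\neq0$, since the $D_i$ span and $\dv F\sim0$. Put $s=c/(2\deg F)$. The pair $(\calY,sD^-)$ is klt, because $\calX$ is $c$-balanced. By the bound on the length of extremal rays (\cite[Theorem 3.25]{KM}), the ray contains a curve $C$ with $-sD^-\cdot C\leq2d$. Since $\dv F\cdot C=0$, we get
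\[\sum m_i|D_i\cdot C|\leq4d/s.\]
Thus, in the basis $D_1,\ldots,D_{b_2}$, the ample cone is defined by inequalities with bounded integer coefficients. There are finitely many such cones. So some $L=\sum_{i\leq b_2}a_iD_i$ with bounded integers $a_i$ is ample. Replace $F$ by a bounded power.
\end{proof}

\begin{proposition}\label{prop:volume}
The volume of $X$ is bounded from below by a positive constant.
\end{proposition}
\begin{proof}
Let $y\in\calY$ be a point of the fixed component whose attracting cell is open. Every homogeneous rational function which is regular at $y$ has degree at least $0$, and it has degree $0$ if it is a unit at $y$.

By the relative effective base point free theorem (\cite[Theorem 2.2.4]{Fu}), a bounded multiple $L'$ of $L$ is globally generated. The base ideal $\mathfrak b$ of the sections of $L'$ vanishing at $y$ has a finite zero set, and the multiplier ideal of $\mathfrak b^{d+1}$ is contained in $\mathfrak m_y^2$. Since $K_\calY\sim0$, Nadel vanishing shows that $(d+2)L'$ generates $1$-jets at $y$. Replace $L$ by this multiple, and $F$ by the corresponding power.

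Choose homogeneous $\sigma_0,\ldots,\sigma_d\in H^0(\calY,L)\subset\C(\calY)$ such that $\sigma_0$ generates $\calO(L)$ at $y$, and the functions $x_i=\sigma_i/\sigma_0$ $(1\leq i\leq d)$ have independent differentials at $y$. Then $dx_1\wedge\cdots\wedge dx_d/\Om$ is a unit at $y$. Hence $\sum\deg x_i=a$, and so $\deg x_i\leq a$. Since $F$ is a section of $\calO(L)$, the function $F/\sigma_0$ is regular at $y$, and so $\deg\sigma_0\leq\deg F$.

The functions $F\sigma_i$ therefore lie in $\calR$ and have degree at most $2\deg F+a$. Their ratios include $x_1,\ldots,x_d$, so $d$ of them are algebraically independent. This bounds the volume of $\calX$ from below. The same follows for $X$, because $\dim\calR_{\leq e}\leq(e+1)^2\dim R_{\leq e}$.
\end{proof}

\begin{theorem}\label{thm:finite}
There are only finitely many conical symplectic varieties of dimension $2n$ with a projective symplectic resolution and $\mu(X)\leq\mu$, up to isomorphism of varieties. The same holds for germs of symplectic varieties, up to analytic isomorphism.
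\end{theorem}
\begin{proof}
By Theorem \ref{thm:XZ}~(1), we may assume that $X$ is $c$-balanced. By Proposition \ref{prop:volume} and Theorem \ref{thm:XZ}~(2), $R$ has a bounded number of homogeneous generators $g_1,\ldots,g_p$, with relations of bounded degree. The brackets $\{g_i,g_j\}$ are also polynomials of bounded degree in the generators.

Consider the condition on weights $(d_0,d_1,\ldots,d_p)$ that, when $g_i$ has weight $d_i$, the relations are homogeneous and the bracket has weight $-d_0$. This is a system of linear equations with bounded integer coefficients, and it has a positive solution. So it has a bounded positive integral solution. For this new grading, $X$ is a conical symplectic variety whose generators have bounded weights. By the main theorem of \cite{Na4}, there are finitely many such varieties in each dimension.

A germ is \'etale locally isomorphic to the vertex of a conical symplectic variety, by Theorem \ref{thm:XZ}~(1), and this does not change $\mu(X)$. A projective crepant resolution of the germ at the vertex extends to one of the whole cone (\cite[Proposition A.7]{Na1}). So the second assertion follows from the first.
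\end{proof}

\begin{corollary}\label{cor:finite}
Fix $n$.
\begin{itemize}
\item[(1)] Up to isomorphism of morphisms of varieties, there are finitely many conical symplectic resolutions of dimension $2n$ for which the rank of the Namikawa--Weyl group, or the second Betti number, is at most a given number.
\item[(2)] Let $Y\to X$ range over the small projective birational morphisms from smooth symplectic varieties of dimension $2n$ onto normal varieties, and let $x$ range over the points of $X$. Then the analytic germs of $Y\to X$ over $x$ fall into finitely many isomorphism classes.
\end{itemize}
\end{corollary}
\begin{proof}
A conical symplectic variety has finitely many projective symplectic resolutions (\cite{Na3}). An $ADE$ diagram with $m$ vertices has at least $m/2$ orbits under its automorphism group. Hence $\mu(X)\leq2\sum\dim V_S\leq2b_2(Y)$, and (1) follows from Theorem \ref{thm:finite}. In (2), $X$ is a terminal symplectic variety, so $\mu(X)=0$. By the last paragraph of the preceding proof, the germ comes from one of finitely many conical symplectic resolutions.
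\end{proof}

\begin{remark}
Neither hypothesis of Theorem \ref{thm:finite} can be dropped. The bound on $\mu(X)$ is needed by Example \ref{eg:sharp}. The existence of a resolution is needed because the quotients of $\C^4$ by cyclic groups acting with weights $(1,1,-1,-1)$ form an infinite family of terminal symplectic singularities.
\end{remark}

Our constants are not effective, and the proof does not produce a list. In dimension four, the hypertoric varieties form two series, obtained by varying the multiplicities $\ell_i$ (\cite{Nag}). Theorems \ref{thm:structure} and \ref{thm:betti} suggest that this pattern is general.

\begin{question}
In a fixed dimension, do all conical symplectic resolutions fall into finitely many series, in each of which only the lengths of the Dynkin diagrams of types $A$ and $D$ in codimension two vary?
\end{question}

\end{document}
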